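# On the hybrid $n$-linear Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $L^p$ bounds, in every degree of multilinearity, for a Hilbert transform that combines

- a *resonant* pair of inputs, which carries a modulation symmetry, with
- arbitrarily many *non-resonant* inputs, evaluated along curves.

For nonzero reals $\alpha\ne\beta$, $\lambda_1,\dots,\lambda_d$ and integers $3\le a_1<\dots<a_d$, we bound
$$\mathrm{p.v.}\int_{\mathbb R} f(x+\alpha t)\,g(x+\beta t)\prod_{j=1}^d h_j(x+\lambda_jt^{a_j})\,\frac{dt}{t}$$
in an open range of exponents. The bounds also hold for the supremum over all truncations and over a family of polynomial modulations. The proof has two components:

- a *low frequency component*, controlled by a monotone phase-space energy that allows the inputs to change with the scale;
- a *high frequency component*, controlled by a single scale estimate that is uniform in the anisotropy.

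## 1. Introduction

The object of this paper is the $n$-linear operator, $n=d+2$,
$$H_n(f,g,\vec h)(x):=\mathrm{p.v.}\int_{\mathbb R} f(x+\alpha t)\,g(x+\beta t)\prod_{j=1}^d h_j(x+\lambda_jt^{a_j})\,\frac{dt}{t}.\tag{1.1}$$
Here $\alpha\neq\beta$ and the $\lambda_j$ are nonzero reals, and $3\le a_1<\dots<a_d$ are integers. Two properties make it *hybrid*.

- **(P1)** *Resonance.* The modulus of $H_n$ is unchanged when $f$ and $g$ are multiplied by $e^{i\beta cx}$ and $e^{-i\alpha cx}$, for any $c\in\mathbb R$.
- **(P2)** *Curvature.* The remaining inputs move at $d$ further rates $t^{a_j}$, so each dyadic range of $t$ involves $d+1$ spatial scales.

There are two reasons to study (1.1).

- Guo, Li and Zhan [GLZ] treat every $n$ along moment curves, where there is no modulation symmetry. With such a symmetry, the known results stop at $n=3$. We are not aware of an earlier bound for a modulation invariant Hilbert transform along a curve with $n\ge4$ inputs.
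- For $n=3$, (1.1) is the case $\lambda_3=0$ of the hybrid transform of Benea, Bernicot and Lie. This case is explicitly left out of their analysis [BBL, Section 1.1].

### 1.1. Main results

Fix a finite, possibly empty, set $\mathcal B$ of integers $b\ge3$, disjoint from $\{a_1,\dots,a_d\}$. Define
$$H_n^*(f,g,\vec h)(x):=\sup_{0<\epsilon<R}\ \sup_{\theta\in\mathbb R^{\mathcal B}}\Big|\int_{\epsilon<|t|<R} f(x+\alpha t)g(x+\beta t)\prod_{j=1}^d h_j(x+\lambda_jt^{a_j})\,e^{i\sum_{b}\theta_bt^b}\frac{dt}{t}\Big|.$$
Call exponents $p_1,p_2\in(2,\infty)$ and $q_1,\dots,q_d\in(1,\infty)$ *admissible* if
$$\frac1r:=\frac1{p_1}+\frac1{p_2}>\frac12\qquad\text{and}\qquad \frac1p:=\frac1r+\sum_j\frac1{q_j}<1 .$$

**Theorem 1.1.** *For every $d\ge0$ and all admissible exponents,*
$$\|H_n^*(f,g,\vec h)\|_p\lesssim\|f\|_{p_1}\|g\|_{p_2}\prod_j\|h_j\|_{q_j}.$$

The principal value (1.1) exists for test functions, so density gives the following.

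**Corollary 1.2.** *For admissible exponents, (1.1) exists almost everywhere and in $L^p$, and $H_n$ is bounded. For instance, $H_n$ maps $L^3\times L^3\times(L^{6d})^d$ into $L^{6/5}$ when $d\ge1$.*

**Remark 1.3** [Scope]. We do not claim that the range is optimal. We do not treat non-integer powers, several resonant pairs, or the case $\lambda_3\ne0$ of [BBL]. The power $2$ is excluded because
$$\beta(x+\alpha t)^2-\alpha(x+\beta t)^2=(\beta-\alpha)x^2+\alpha\beta(\alpha-\beta)t^2$$
produces a quadratic resonance, for which our single scale estimate is false.

### 1.2. Outline of the main ideas and structure of the paper

Section 2 splits the operator into two components.

**Part I. The low frequency component.** At small scales this is a bilinear Hilbert transform whose dual function is multiplied by $d$ averages at much finer scales. The dual function therefore changes with the scale.

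- Section 3 constructs a convex energy that increases with the frequency resolution. Its increments dominate the bilinear Hilbert form, and by convexity a change of input costs only a linear term.
- Section 4 bounds that linear term by the increments of the same energy at the finer levels. This gives an induction on the number of curved factors.
- Section 5 passes to $L^p$ bounds.

**Part II. The high frequency component.**

- Section 6 proves power decay at one scale. Degree lowering replaces the curved factors, one at a time, by polynomial phases. A functional equation then shows that the resonant pair cannot absorb these phases.
- Section 7 sums over the scales, using the energy again.

### 1.3. Historical background and context

- **(I)** *Two inputs.* The flat case is due to Lacey and Thiele [LT], and its maximal truncations to Lacey [La]. Curved and hybrid cases are treated in [Li], [Lie1], [GL], [Lie2]. Maximal modulations go back to Stein and Wainger [SW]. With $d=0$ and a single power $b$, our supremum over $\theta$ is the operator of [BBLV].
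- **(II)** *Three or more inputs.* The curved trilinear case is due to Hu and Lie [HL], the moment curve to [GLZ], and the hybrid trilinear case to [BBL]. A bound for the flat trilinear transform is announced in [OA] and extended in [Hu]. We use none of these results.
- **(III)** *Methods.*
  - The energy is inspired by the heat flow monotonicity of [BCCT], Carlen's identity [Ca] and Kovač's telescoping [Ko]. Its cubic homogeneity was suggested by the $L^3$ estimates in [OA].
  - The stopping time is that of sparse domination [CDO].
  - Section 6 uses PET induction [Be] and degree lowering [Pe], [PP], whose real-variable form is in [KMPW]. Its base case is in the spirit of Christ's sublevel set estimates [Ch]. Arithmetic relatives appear in [Ku], [BGS].
  - The splitting in Section 7 follows the sparse–uniform dichotomies of [HL], [BBL].

## 2. A preliminary discretization: the two main components

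### 2.1. Preparatives: notations

Constants may depend on $\alpha,\beta,\lambda_j,a_j,\mathcal B$ and the exponents. Put $D=\max(\mathcal B\cup\{1\})$ and $M_su=(M|u|^s)^{1/s}$, where $M$ is the Hardy–Littlewood maximal operator.

Let $\mathsf p_L(x)=\pi^{-1}L/(L^2+x^2)$. Then $\mathsf p_L*\mathsf p_{L'}=\mathsf p_{L+L'}$. Also $\mathsf p_L(x-y)\approx\mathsf p_{L'}(x)$ when $L\approx L'$ and $|y|\lesssim L$. An $L^1$-normalized Schwartz kernel at scale $L$ is $O(\mathsf p_L)$.

Besides classical Littlewood–Paley and Calderón–Zygmund theory, we use the following facts.

- **(F1)** *Shifted square function* [MS]. Let $\psi_k$ be the $L^1$-normalized dilates of a mean zero Schwartz function at geometric scales $\ell_k$. For $1<q<\infty$,
$$\Big\|\Big(\sum_k|\psi_k*h(\cdot+v\ell_k)|^2\Big)^{1/2}\Big\|_q\lesssim\log(2+|v|)\|h\|_q .$$
- **(F2)** *Van der Corput* [SW]. If a real polynomial $P$ of degree at most $D$ has a nonconstant coefficient of modulus at least $K$, then $|\int_Je^{iP}G|\lesssim K^{-1/D}\|G\|_{BV}$ for intervals $J\subset[-C,C]$.
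- **(F3)** *Remez.* A polynomial of bounded degree that is at most $A$ in modulus on a subset of $[-C,C]$ of measure $\delta$ has coefficients $O(A\delta^{-C})$.
- **(F4)** *Box Cauchy–Schwarz.* If $|b_i|\le1$ and $b_i$ does not depend on $w_i$, then
$$\Big|\mathbb E_wX(w)\prod_{i\le s}b_i(w)\Big|^{2^s}\le\mathbb E_{w^0,w^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}X(w^\omega).$$
Here $w^\omega=(w_i^{\omega_i})_i$ and $\mathcal C$ is complex conjugation.
- **(F5)** *Interpolation* [Th, Chapter 3]. A multilinear form of restricted type for all Hölder tuples near a given one, with all exponents in $(1,\infty)$, is bounded at that tuple.

### 2.2. Preliminary discretization

Write $1/t=\sum_k2^k\rho(2^kt)$, with $\rho$ smooth, odd and supported in $\{1/2\le|t|\le2\}$. Put $a_0=1$ and $\ell_{i,k}=2^{-a_ik}$. We call $i\in\{0,\dots,d\}$ a *level*; a level is *coarser* when $\ell_{i,k}$ is larger. Set
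$$A_{0,k}(x,y)=f(x+\alpha\ell_{0,k}y)\,g(x+\beta\ell_{0,k}y),\qquad A_{j,k}(x,y)=h_j(x+\lambda_j\ell_{j,k}y).$$
Hölder's inequality in $t$ gives
$$\sup_k\int_{1/2\le|t|\le2}\prod_i|A_{i,k}(x,t^{a_i})|\,dt\lesssim\mathcal M:=M_{p_1/p}f\,M_{p_2/p}g\prod_jM_{q_j/p}h_j.\tag{2.1}$$
Since $p>1$, $\mathcal M$ obeys the bound of Theorem 1.1.

We linearize the suprema. Up to $O(\mathcal M)$, it remains to bound
$$\sum_{k\in\mathcal K(x)}\int\prod_iA_{i,k}(x,t^{a_i})\,e^{i\sum_b\theta_b(x)2^{-bk}t^b}\rho(t)\,dt .$$
Here $\mathcal K(x)$ is an interval within a fixed finite range, and the scales $|k|\le C_0$ are omitted throughout.

Let $\Theta_k(x)=\max_b|\theta_b(x)|2^{-bk}$. On the interval of $k$ where $\Theta_k(x)\le1$, we replace the exponential by $1$ at a total cost $O(\mathcal M)$, and we set $m_\theta=-1$. For each $m_\theta\ge1$ and each $x$, at most one $k$ satisfies $2^{m_\theta-1}<\Theta_k(x)\le2^{m_\theta}$.

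Fix even functions $\phi_i$ of integral one. We take $\phi_0\in C_c^\infty$. For $j\ge1$ we take $\widehat{\phi_j}\in C_c^\infty$, equal to $1$ near the origin. Define
$$A^{\psi,m}_{i,k}(x,y)=\int A_{i,k}(x,y-2^{-m}v)\psi(v)\,dv,\qquad \bar A_{i,k}(x)=A^{\phi_i,0}_{i,k}(x,0).$$
Then $A_{i,k}=\sum_{m\ge-1}A^{(m)}_{i,k}$, where
$$A^{(-1)}=\bar A,\qquad A^{(0)}=A^{\phi_i,0}-\bar A,\qquad A^{(m)}=A^{\psi_i,m}\quad(m\ge1),$$
and $\psi_i=\phi_i-\tfrac12\phi_i(\cdot/2)$. Note that
$$A^{(0)}(x,y)=\int_0^yA^{\phi_i',0}(x,v)\,dv.\tag{2.2}$$

Expanding the product gives terms $T_{k,\mathbf m}$ indexed by $\mathbf m=(m_\theta,m_0,\dots,m_d)$. When $m_\theta\ge1$, the term includes the indicator of the condition on $\Theta_k$.

Suppose $m_\theta=-1$. The term with all $m_i=-1$ vanishes, because $\int\rho=0$. The terms with exactly one $m_i\ge0$ add up to
$$T^{lo}_i(x)=\sum_{k\in\mathcal K(x)}\Big(\int A_{i,k}(x,t^{a_i})\rho(t)\,dt\Big)\prod_{i'\ne i}\bar A_{i',k}(x),$$
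with a new interval $\mathcal K(x)$. The bracket equals $A_{i,k}^{\psi,0}(x,0)$ for some $\psi\in C_c^\infty$ of mean zero.

We call the remaining $\mathbf m$ *high*. Thus either $m_\theta\ge1$, or at least two of the $m_i$ are nonnegative. Let $m$ denote the largest entry of $\mathbf m$.

### 2.3. The two main components: statements

Let $|f|\le\mathbf 1_{E_1}$, $|g|\le\mathbf 1_{E_2}$ and $|h_j|\le\mathbf 1_{E_j'}$. For a further set $E_0$ put
$$\Pi=|E_0|^{1/p'}|E_1|^{1/p_1}|E_2|^{1/p_2}\prod_j|E_j'|^{1/q_j}.$$

**Theorem 2.1** [Low frequency]. *For admissible exponents, $\int_{E_0}|T_i^{lo}|\lesssim\Pi$.*

**Theorem 2.2** [High frequency]. *For admissible exponents there is $\delta>0$ such that $\sum_k\int_{E_0}|T_{k,\mathbf m}|\lesssim2^{-\delta m}\Pi$ for all high $\mathbf m$.*

The constants do not depend on the linearization, and the admissible range is open. So Theorem 1.1 follows from these two theorems and (F5).

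# Part I. Treatment of the low frequency component

## 3. A monotone energy

We consider triples $\mathbf u=(f,g,F)$ of $L^2$ functions, and put
$$\gamma_f=\beta,\qquad\gamma_g=-\alpha,\qquad\gamma_F=\alpha-\beta .$$
A frequency $\eta$ of the component $u$ has *reduced frequency* $\eta/\gamma_u$. The following observation is a direct computation.

**(3.1)** If $\eta_f+\eta_g+\eta_F=0$, the three reduced frequencies have pairwise distances comparable to $|\alpha\eta_f+\beta\eta_g|$.

Let $\sigma L\gtrsim1$. Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{\nu\in\mathbb Z}\chi(\cdot-\nu)=1$. Let $u_\nu$ be given by the multiplier $\chi(\eta/(\gamma_u\sigma)-\nu)$, and set
$$[u]_\nu=(\mathsf p_L*|u_\nu|^2)^{1/2}.$$
This function is comparable to a constant on intervals of length $L$. Parseval's identity gives $\sum_\nu[u]_\nu^2\lesssim\mathsf p_L*|u|^2$. For a large constant $R$ define
$$\mathcal D_{\sigma,L}(\mathbf u)=\sum_{u,v}\ \sum_{3\le|\nu-\nu'|\le R}\int\min([u]_\nu,[v]_{\nu'})^2\max([u]_\nu,[v]_{\nu'})\,dx,$$
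where $u,v$ run over the three components.

For $\xi\in\mathbb R$, let $\mathcal G_\xi$ act on $u$ by the multiplier $e^{-z^2/4}$, where $z=(\eta/\gamma_u-\xi)/\sigma$. Choose $\kappa_u\ge1/8$ with
$$\tfrac18+3\kappa_u=C_1\gamma_u^2,\tag{3.2}$$
the constant $C_1$ being the same for all $u$. Let $\mathsf g_u$ be the Gaussian probability kernel with multiplier $\exp(-(\kappa_u-\frac18)\eta^2/(\gamma_u\sigma)^2)$. Then $\mathsf p_L*\mathsf g_u\approx\mathsf p_L$. Put
$$H(x,\xi)=\sum_u\mathsf p_L*\mathsf g_u*|\mathcal G_\xi u|^2(x),\qquad\mathcal E_{\sigma,L}(\mathbf u)=\iint H^{3/2}\,dx\,\frac{d\xi}\sigma .$$

We have $H\lesssim\mathsf p_L*|\mathbf u|^2$, and Plancherel's identity in $\xi$ gives
$$\int|\mathcal G_\xi u|^2\,\frac{d\xi}\sigma\lesssim\mathsf p_{1/\sigma}*|u|^2 .\tag{3.3}$$
Consequently
$$\mathcal E_{\sigma,L}(\mathbf u)\lesssim\big\|\mathsf p_L*|\mathbf u|^2\big\|_\infty^{1/2}\,\|\mathbf u\|_2^2.\tag{3.4}$$

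**Lemma 3.1** [Monotonicity]. *The energy is convex in $\mathbf u$, nonincreasing in $L$ and nondecreasing in $\sigma$. Moreover $\mathcal D_{\sigma,L}\lesssim\mathcal E_{2\sigma,L}-\mathcal E_{\sigma,L}$.*

*Proof.* Convexity holds because $H^{1/2}$ is a seminorm. Monotonicity in $L$ follows from the semigroup property and Jensen's inequality.

Write $|\mathcal G_\xi u|^2$ as a double integral over frequencies $\eta,\eta'$, with corresponding variables $z,z'$ and mean $\bar z=(z+z')/2$. The symbol of $H$ is then
$$e^{-\bar z^2/2-\kappa_u(z-z')^2}\,e^{-L|\eta-\eta'|}.$$
Let $H[P]$ denote $H$ with an extra factor $P$ inserted in the symbol. Differentiation gives
$$\sigma\partial_\sigma H=H[\bar z^2+2\kappa_u(z-z')^2],\qquad\sigma\partial_\xi H=H[\bar z],$$
$$\sigma^2\partial_\xi^2H=H[\bar z^2]-H,\qquad\sigma^{-2}\partial_x^2H=-H[\gamma_u^2(z-z')^2].$$
Below, all integrals are against $dx\,d\xi/\sigma$. Multiply the third identity by $H^{1/2}$ and integrate by parts:
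$$\int H^{3/2}=\int H^{1/2}H[\bar z^2]+\tfrac12\int H^{-1/2}H[\bar z]^2 .$$
Insert this in $\sigma\partial_\sigma\mathcal E=\int(\frac32H^{1/2}\sigma\partial_\sigma H-H^{3/2})$. Using $\bar z^2=zz'+(z-z')^2/4$ and (3.2), we obtain
$$\sigma\partial_\sigma\mathcal E=\frac12\int H^{1/2}\Big(H[zz']-\frac{H[\bar z]^2}H\Big)-\frac{C_1}{\sigma^2}\int H^{1/2}\partial_x^2H .$$
The last term, with its sign, is nonnegative after an integration by parts. The bracket equals
$$V:=\min_{\vartheta\in\mathbb R}H[(z-\vartheta)(z'-\vartheta)].$$
The quantity being minimized is $H$ with $\mathcal G_\xi$ replaced by the multiplier $(z-\vartheta)e^{-z^2/4}$. Hence $V\ge0$ and
$$\sigma\partial_\sigma\mathcal E\ge\tfrac12\int H^{1/2}V.$$

Now fix $3\le|\nu-\nu'|\le R$ and $\xi\in\sigma[\nu,\nu+1]$. Form $H$ and $V$ with any parameter $\sigma'\in[\sigma,2\sigma]$. The multipliers defining $u_\nu$ and $v_{\nu'}$ are bump functions times $e^{-z^2/4}$, so $[u]_\nu^2+[v]_{\nu'}^2\lesssim H$.

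Their supports are at distance at least $\sigma$ from each other. So for each $\vartheta$, one of the two is also a bump function times $(z-\vartheta)e^{-z^2/4}$, with uniform bounds. Therefore $\min([u]_\nu,[v]_{\nu'})^2\lesssim V$. Integrating in $x,\xi,\sigma'$ and summing proves the lemma. ∎

Up to a constant, the gradient of $\mathcal E$ in the component $u$ is
$$G^u=\int\mathcal G_\xi(w_\xi\,\mathcal G_\xi u)\frac{d\xi}\sigma,\qquad w_\xi=\mathsf p_L*\mathsf g_u*H^{1/2}\lesssim H^{1/2}.$$
Let $G^u_\Omega$ be the part of this integral with $\xi\in\Omega$. By Cauchy–Schwarz,
$$|G^u_\Omega|\lesssim(\mu_\Omega\,\omega_\Omega)^{1/2},\qquad\mu_\Omega=\int_\Omega H\frac{d\xi}\sigma,\quad\omega_\Omega=\int_\Omega\mathsf p_{1/\sigma}*|\mathcal G_\xi u|^2\frac{d\xi}\sigma .\tag{3.5}$$

Suppose now that $\sigma_{k+1}\ge2\sigma_k$ and $L_{k+1}\le L_k$, and write $\mathcal E_k=\mathcal E_{\sigma_k,L_k}$. Let $\mathbf u_k$ be any sequence of triples, and let $G_k^u$ be the gradient of $\mathcal E_{k+1}$ at $\mathbf u_k$. Lemma 3.1 bounds $\mathcal D_{\sigma_k,L_k}(\mathbf u_k)$ by a multiple of $\mathcal E_{k+1}(\mathbf u_k)-\mathcal E_k(\mathbf u_k)$. Convexity and telescoping then give
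$$\sum_k\mathcal D_{\sigma_k,L_k}(\mathbf u_k)\lesssim\sup_k\mathcal E_k(\mathbf u_k)+\sum_k\sum_u|\langle u_{k+1}-u_k,G_k^u\rangle| .\tag{3.6}$$

## 4. The local estimate

We work in the following setting, with $k$ in a finite interval.

- $L_k\le1$ and $L_{k+1}=L_k/2$.
- $N_{i,k}$ is geometric in $k$ with ratio $2^{a_i}$, and $N_{0,k}L_k\ge1$. Also $N_{i-1,k}\le\varepsilon_kN_{i,k}$, where $\sum_k\varepsilon_k$ is small.
- Each $u\in\{f,g,f_0\}$ is supported in $[-C,C]$ and has $\|u\|_s\lesssim1$ for a fixed $s>2$. The function $u_k$ is the restriction of $u$ to a set that decreases with $k$, and $\mathsf p_{L_k}*|u_k|^2\lesssim1$.
- $\|h_j\|_\infty\le1$. The operator $P_{j,k}$ is convolution with a dilate of $\phi_j$ at frequency scale $N_{j,k}$. The symbol $Q_{j,k}$ denotes a smooth multiplier operator supported where $|\eta|\approx N_{j,k}$.

Put $\sigma_{j,k}=cN_{j,k}$, and
$$F_{j,k}=f_{0,k}\prod_{i>j}P_{i,k}h_i,\qquad\mathcal D_{j,k}=\mathcal D_{\sigma_{j,k},L_k}(f_k,g_k,F_{j,k}).$$
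We choose $c$ small and then $R$ large. Then, after division by $\gamma_F\sigma_{j,k}$, the spectra of the given $Q_{j,k}$ and of $P_{j,k+1}-P_{j,k}$ lie in $100\le|\eta|\le R-100$.

**Proposition 4.1** [Anisotropic energy estimate].

(a) *$\sum_k\mathcal D_{j,k}\lesssim1$ for $0\le j\le d$.*

(b) *Let $B_k(x)=\int f_k(x+\alpha L_kv)g_k(x+\beta L_kv)\phi_0(v)\,dv$. For $1\le j\le d$,*
$$\sum_k\Big|\int B_k\prod_{1\le i<j}P_{i,k}h_i\cdot Q_{j,k}h_j\cdot F_{j,k}\Big|\lesssim1 .$$

*Proof.* Put $\mathcal N=\sup_{L\lesssim1}\mathsf p_L*(|f|^2+|g|^2+|f_0|^2)$. Its $L^{s/2}$ norm on $[y,y+1]$ is $O((1+|y|)^{-2})$. The square function $(\sum_k|Q_{j,k}h_j|^2)^{1/2}$ is bounded in every $L^q$, $q<\infty$, on unit intervals. Therefore
$$\sum_k\int|Q_{j,k}h_j|^2\,\mathcal N\lesssim1.\tag{4.1}$$

*Step 1: a weighted inequality.* Fix $j\ge1$. Frequency indices refer to the grid of size $\sigma_{j,k}$, and we suppress $k$ where possible. Write $\nu'\sim\nu$ for $10\le|\nu'-\nu|\le R-5$.

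Suppose nonnegative functions $\mu_\nu,\omega_\nu$ satisfy $\mu_\nu\lesssim\mathsf p_L*\mu_\nu$, $\sum_\nu\omega_\nu\lesssim\mathcal N$, and
$$\mu_\nu\lesssim\sum_{u\in\{f_k,g_k,F_{j,k}\}}\ \sum_{|\nu''-\nu|\le5}[u]_{\nu''}^2+e_\nu,\qquad\sum_{k,\nu}\int e_\nu\lesssim1.\tag{4.2}$$
We claim that
$$\sum_k\sum_{\nu'\sim\nu}\int|Q_{j,k}h_j|\,|(F_{j,k})_{\nu'}|\,(\mu_\nu\omega_\nu)^{1/2}\lesssim1+\sum_k\mathcal D_{j,k}.\tag{4.3}$$

The integrand is at most $|Q_{j,k}h_j|^2\omega_\nu+\mu_\nu|(F_{j,k})_{\nu'}|^2$. The first term is handled by (4.1). The integral of the second is $\lesssim\int\mu_\nu[F_{j,k}]_{\nu'}^2$. All brackets are $O(1)$, so a product of two squared brackets is $\lesssim\min^2\max$. Now (4.2) gives (4.3).

*Step 2: proof of (a).* We use downward induction. Assume (a) for all $j>i$, and apply (3.6) at level $i$.

The energies are $O(1)$ by (3.4). By (3.5) and (3.3), $|G^u_k|\lesssim\mathcal N^{1/2}$. Since the supports decrease, $\sum_k|u_{k+1}-u_k|\le|u|$ for $u=f,g,f_0$. So these changes cost $\int|u|\mathcal N^{1/2}\lesssim1$.

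The rest of $F_{i,k+1}-F_{i,k}$ is a sum over $j>i$ of the terms
$$X=Y\cdot(P_{j,k+1}-P_{j,k})h_j\cdot F_{j,k},\qquad Y=\prod_{i<i'<j}P_{i',k+1}h_{i'}.$$
The factor $Y$ is bounded, with spectrum $O(\varepsilon_kN_{j,k})$. Let $X_{\nu'}$ be $X$ with $F_{j,k}$ replaced by $(F_{j,k})_{\nu'}$. Split $G=G^F_k$ according to $\Omega_\nu=\sigma_{j,k}[\nu,\nu+1]$.

The Gaussians $\mathcal G_\xi$ have width $O(\varepsilon_k\sigma_{j,k})$. Hence Plancherel's theorem gives the following.

**Tail bound.** Suppose $Y_{\nu,\nu'}$ has reduced spectrum at distance $\gtrsim(1+|\nu-\nu'|)\sigma_{j,k}$ from $\Omega_\nu$, and $\|Y_{\nu,\nu'}\|_2\lesssim\|v_{\nu'}\|_2$. Then
$$\sum_\nu\int_{\Omega_\nu}\Big\|\mathcal G_\xi\sum_{\nu'}Y_{\nu,\nu'}\Big\|_2^2\,\frac{d\xi}{\sigma_{i,k+1}}\lesssim\varepsilon_k^2\|v\|_2^2 .$$

This applies to $X_{\nu'}$ when $\nu'\not\sim\nu$. Since $w_\xi\lesssim1$, we obtain
$$\langle X,G\rangle=\sum_{\nu'\sim\nu}\langle X_{\nu'},G_{\Omega_\nu}\rangle+O(\varepsilon_k).$$
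By (3.5) and (4.3), it remains to check (4.2) for $\mu_\nu=\mu_{\Omega_\nu}$. The other two hypotheses of Step 1 are immediate.

For the components $f_k$ and $g_k$, separate the pieces with $|\nu''-\nu|\le5$ from the others. The former are handled by (3.3). The latter go into $e_\nu$ by the tail bound.

For the third component, split $P_{j,k}h_j$ into a part with very low frequency and an annular part $Q'_{j,k}h_j$. This gives
$$F_{i,k}=Y'F_{j,k}+O(|Q'_{j,k}h_j|\,|f_0|),$$
where $Y'$ is bounded and has reduced spectrum in $[-\sigma_{j,k},\sigma_{j,k}]$. The second term goes into $e_\nu$, by (3.3) and (4.1). The first is treated like $f_k$, using the pieces $Y'(F_{j,k})_{\nu''}$. This proves (a).

*Step 3: proof of (b).* Truncate $\widehat{\phi_0}$ smoothly at a small multiple of $\sigma_{j,k}L_k$. This changes $\phi_0$ by $O(\varepsilon_k\mathsf p_1)$, and hence $B_k$ by $O(\varepsilon_k)$.

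Let $B_{k,\nu}$ be the resulting average with $f_k$ replaced by $(f_k)_\nu$. Only the pieces $(g_k)_{\nu''}$ with $|\nu''-\nu|\le2$ contribute to it. Thus
$$|B_{k,\nu}|\lesssim\mu_\nu:=\sum_{|\nu''-\nu|\le2}([f_k]_{\nu''}^2+[g_k]_{\nu''}^2).$$
Its spectrum lies in $-\gamma_F\sigma_{j,k}[\nu-2,\nu+2]$, so it interacts with $(F_{j,k})_{\nu'}$ only when $\nu'\sim\nu$. Apply (4.3) with $\omega_\nu=\mu_\nu$, and then (a). ∎

## 5. Proof of Theorem 2.1

### 5.1. Bounds for the resonant pair

A mean zero $\psi\in C_c^\infty$ has an *annular decomposition*
$$\psi=\sum_{l\in\mathbb Z}c_l\,2^l\psi^l(2^l\cdot),\qquad|c_l|\lesssim\min(2^l,2^{-3l}).\tag{5.1}$$
The $\psi^l$ are uniformly Schwartz, with spectrum in $\{1/2\le|\eta|\le2\}$.

**Proposition 5.1.** *Let $p_1,p_2\in(2,\infty)$, and let $\psi\in C_c^\infty$ have mean zero. Each of the following has $L^r$ norm $\lesssim\|f\|_{p_1}\|g\|_{p_2}$.*

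(i) *For $r\le2$, uniformly in $m\ge0$: $\big(\sum_k\int_{-2}^2|A_{0,k}^{\psi,m}(x,y)|^2dy\big)^{1/2}$.*

(ii) *For $r<2$ and $\|h_j\|_\infty\le1$: the part $k>0$ of $T_i^{lo}$.*

(iii) *For $r<2$: $\sum_{k\in\mathcal K(x)}Z_k(x)A_{0,k}^{\psi,0}(x,0)$, where $|Z_k|\le1$ and $Z_k$ has Lipschitz constant at most $2^{k-|k|/2}$.*

*Proof.* By taking differences we may assume $\mathcal K(x)=[k_{\min},\kappa(x)]$. In (ii) and (iii) we pair with $f_0\in L^{r'}$. Fix $s>2$ smaller than $p_1,p_2$, and in those two cases also smaller than $r'$.

*Stopping time.* Select all dyadic intervals of length $2^{-k_{\min}}$. Inside a selected $I_0$, select the maximal dyadic $I$ for which the $L^s$ average of $f$, $g$ or $f_0$ on $CI$ exceeds $C'$ times its average on $CI_0$. For $C'$ large, these cover at most half of $I_0$. Iterate.

Let $V_k$ be the union of the dyadic intervals of length $2^{-k}$ in $I_0$ that lie in no newly selected interval. Let $U_k$ be the union of their $C$-fold dilates. Every $(x,k)$ satisfies $x\in V_k$ for exactly one $I_0$.

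The kernels acting on the pair have compact support. So in the contribution of $I_0$ we may use
$$f_k=f\mathbf 1_{U_k},\qquad g_k=g\mathbf 1_{U_k},\qquad f_{0,k}=f_0\mathbf 1_{V_k}\mathbf 1_{k\le\kappa}.$$
Normalize $|I_0|$ and the three averages on $CI_0$ to be $1$. These functions are then as in Section 4, for any $L_k\ge\ell_{0,k}$.

We show that $I_0$ contributes $O(1)$; in case (i) this refers to the squared $L^2$ norm. Summing over the selected intervals then bounds the forms in (ii) and (iii) by $\int M_sf\,M_sg\,M_sf_0$. Since $r\le2$, it bounds the $r$-th power of the norm in (i) by $\int(M_sf\,M_sg)^r$. This suffices.

*Case (ii) with $i\ge1$.* Apply (5.1) to the kernel at level $i$. Take $N_{i,k}=2^l/\ell_{i,k}$, and $N_{i',k}=1/\ell_{i',k}$ at the other levels. The scales $k\le C(1+|l|)$ contribute $O(1)$ each. Proposition 4.1(b) handles the others. The sum in $l$ converges.

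*The remaining cases.* Apply (5.1) to the kernel of the pair, with $m=0$ in (ii) and (iii). Put
$$N_{0,k}=2^{m+l}/\ell_{0,k},\qquad L_k=\max(\ell_{0,k},1/N_{0,k}).$$
There are $O(1+|l|)$ scales with $L_k>1$ or $|k|\le C(1+|l|)$. Each contributes $O(1+2^l)$, and we discard them.

In (i), only products $f_\nu g_{\nu'}$ with $3\le|\nu-\nu'|\le R$ occur. Their spectra in $x$ have bounded overlap. Hence scale $k$ contributes
$$\lesssim\sum\int[f_k]_\nu^2[g_k]_{\nu'}^2\lesssim\mathcal D_{0,k}.$$

In (iii), replace $Z_k$ by a smooth projection onto frequencies much smaller than $\sigma_{0,k}$. The error $O(2^{|l|-|k|/2})$ is summable over the remaining scales. In (ii), put $Z_k=1$.

By (3.1), only triples of indices with all pairwise differences between $3$ and $R$ occur. The kernel is $O((1+2^l)\mathsf p_{L_k})$, so Cauchy–Schwarz bounds scale $k$ by
$$(1+2^l)\sum\int[f_k]_{\nu_1}[g_k]_{\nu_2}[F_{0,k}]_{\nu_3}.$$
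A product of three numbers is at most the largest times the square of the second largest. So this is $\lesssim(1+2^l)\mathcal D_{0,k}$.

Now apply Proposition 4.1(a), with $d=0$ in (i) and (iii), and sum in $l$. ∎

### 5.2. Small scales

By Proposition 5.1(ii), the part $k>0$ of $T_i^{lo}$ is bounded when all $q_j=\infty$. We lower the $q_j$ to $1$, one at a time.

Suppose that, with the other inputs fixed and normalized, $h_j\mapsto T$ maps $L^\infty$ to $L^{r_0,\infty}$. We have
$$T=\sum_k\Gamma_k\cdot(\varphi_k*h_j),$$
where the $\varphi_k$ are dilates of a fixed Schwartz function, and
$$|\Gamma_k|\lesssim\Gamma:=M_2f\,M_2g\prod_{j'\ne j}Mh_{j'}\in L^{r_0,\infty}.$$

Let $\|h_j\|_1=1$, $\lambda>0$ and $1/r_1=1+1/r_0$. Perform the Calderón–Zygmund decomposition of $h_j$ at height $\lambda^{r_1}$.

- The good part has output exceeding $\lambda$ on a set of measure $O(\lambda^{(r_1-1)r_0})=O(\lambda^{-r_1})$.
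- The doubled bad intervals have total measure $O(\lambda^{-r_1})$.
- Outside them, the output of the bad part is at most $\Gamma$ times a function of $L^1$ norm $O(1)$. This product lies in $L^{r_1,\infty}$.

Thus weak type bounds hold whenever every $q_j\in\{1,\infty\}$. Their geometric means give Theorem 2.1 for $k>0$.

### 5.3. Large scales

For $k<0$ the pair is the finest level. If $d=0$, apply Proposition 5.1(iii). Otherwise put $1/q=\sum_j1/q_j$ and normalize all inputs.

We reduce to sums $\sum_kZ_kA_{0,k}^{\psi,0}(x,0)$ in which

**(5.2)** $Z_k$ has spectrum $O(2^{k-|k|/2})$, and $\|\sup_k|Z_k|\|_q\lesssim1$.

For $T_0^{lo}$, take $Z_k=\prod_j\bar A_{j,k}$.

For $T_j^{lo}$ with $j\ge1$, apply (5.1) at level $j$ and discard the scales $|k|\le C(1+|l|)$ as before. Start with
$$Z_k=\sum_{k'\le k}Q_{j,k'}h_j\prod_{i>j}\bar A_{i,k'}.$$
The summands have lacunary spectra, so Littlewood–Paley theory bounds $\sup_k|Z_k|$ in the appropriate Lebesgue space. Incorporate the finer levels $i=j-1,\dots,1$ in turn, using
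$$\sum_{k'\le k}(Z_{k'}-Z_{k'-1})\bar A_{i,k'}=Z_k\bar A_{i,k}-\sum_{k'\le k}Z_{k'-1}(\bar A_{i,k'}-\bar A_{i,k'-1}).$$
The last sum again has lacunary spectra. So the left side is a new $Z_k$ with the corresponding maximal bound, and the final $Z_k$ satisfies (5.2).

Apply the same identity with $i=0$. It leaves a boundary term, bounded by $\sup_k|Z_k|\,M_2f\,M_2g$, and a sum of the desired form.

Let $Z^*=M(\sup_k|Z_k|)$. On $\{Z^*\le\tau\}$, each $Z_k$ is $O(\tau)$ and has Lipschitz constant $O(\tau2^{k-|k|/2})$. Extend it from this set to $\mathbb R$ with the same bounds. By Proposition 5.1(iii), the sum exceeds $\lambda$ on a set of measure
$$\lesssim\tau^{-q}+(\tau/\lambda)^r .$$
The choice $\tau=\lambda^{p/q}$ gives $O(\lambda^{-p})$. This completes the proof of Theorem 2.1. ∎

# Part II. Treatment of the high frequency component

## 6. The single scale estimate

Let $L_0,\dots,L_d$ be nonzero reals. We work on a circle of length at least $\max|L_i|$, with normalized mean $\mathbb E_x$. All functions are bounded by $1$, and the $\theta_b$ are measurable.

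An *amplitude* is a function $\varrho(x,t)$, supported in $1/2\le|t|\le2$, with $\|\varrho(x,\cdot)\|_{BV}\le1$ for all $x$. Put
$$\Lambda=\mathbb E_x\int f(x+\alpha L_0t)\,g(x+\beta L_0t)\prod_{j=1}^dh_j(x+L_jt^{a_j})\,e^{i\sum_b\theta_b(x)t^b}\varrho(x,t)\,dt .$$

**Theorem 6.1** [Uniform smoothing]. *There is $c>0$ such that the following hold for $K\ge1$, uniformly in the $L_i$ and in the circle.*

(a) *If $\max_b|\theta_b(x)|\ge K$ whenever $\varrho(x,\cdot)\not\equiv0$, then $|\Lambda|\lesssim K^{-c}$.*

(b) *Replacing any one $h_j$ by $h_j^K:=\int_0^1h_j(\cdot+L_ju/K)\,du$ changes $\Lambda$ by $O(K^{-c})$.*

An amplitude is within $O(\eta)$ in $L^1_t$ of a step function of mesh $\eta$. So it suffices to treat $\varrho=f_0(x)\mathbf 1_J(t)$, with $J$ an interval. In this section $0<\delta\le1/2$, and $C$ changes from line to line.

### 6.1. The resonant pair: $d=0$

Suppose $|\Lambda|\ge\delta$ under the hypothesis of (a). We show that $K\le\delta^{-C}$. By scaling and pigeonholing, assume $L_0=1$ and $\operatorname{supp}f_0\subset[0,1]$.

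Use the coordinates $y=x+\alpha t$ and $z=x+\beta t$. Let
$$S(y,z)=\sum_bb\,\theta_b(x)t^{b-1}$$
be the $t$-derivative of the phase. For each $x$ it is a polynomial in $t$ of degree at most $D-1$, divisible by $t^2$.

*Step 1: a functional equation.* Remove $f$ and $g$ by (F4). This leaves an integral over $(y,y',z,z')$ of size $\gtrsim\delta^4$.

Translation in the direction $(\alpha,\alpha,\beta,\beta)$ fixes the four values of $x$ and shifts the four values of $t$ equally. Along each such line, the integrand is a constant times a polynomial phase on an interval. By (F2),
$$S(y,z)-S(y',z)-S(y,z')+S(y',z')=O(\delta^{-C})$$
on a set of quadruples of measure at least $\delta^C$, with all four $x$ in $\operatorname{supp}f_0$. Fixing $(y',z')$, we obtain functions $\xi,\eta$ with
$$S(y,z)=\xi(y)+\eta(z)+O(\delta^{-C})\tag{6.1}$$
on a bounded set $E$ of measure at least $\delta^C$.

*Step 2: $\xi$ and $\eta$ are polynomials.* Let $N=D-2$. By Hölder's inequality there are $u_0=0,u_1,\dots,u_N$, separated by $\delta^C$, such that
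$$E'=\{(x,t):(x,t+u_i)\in E\text{ for all }i\}$$
has measure at least $\delta^C$. Put
$$w_i(t)=\prod_{i'\ne i}\frac{(t+u_{i'})^2}{u_i-u_{i'}} .$$
The $N$-th divided difference of $S/t^2$ vanishes. So $\sum_iw_i(t)$ times the value of $S$ at $(x,t+u_i)$ is zero. With $t=(y-z)/(\alpha-\beta)$, it follows that on $E'$ the functions
$$G_1(y,z)=\sum_iw_i(t)\,\xi(y+\alpha u_i),\qquad G_2(y,z)=-\sum_iw_i(t)\,\eta(z+\beta u_i)$$
differ by $O(\delta^{-C})$. Here $G_1$ is a polynomial in $z$, and $G_2$ is a polynomial in $y$, each of degree at most $2N$.

Discard the $y$ whose fibre in $E'$ is small. Choose $\delta^C$-separated points $z_0,\dots,z_{2N}$ such that the set $Y$ of remaining $y$ with all $(y,z_i)\in E'$ has measure at least $\delta^C$.

For $y\in Y$, Lagrange interpolation in $z$ expresses $G_1(y,y)$ through the values $G_2(y,z_i)$, up to $O(\delta^{-C})$. The result is a polynomial in $y$. Since $u_0=0$, we have $G_1(y,y)=w_0(0)\xi(y)$, and $|w_0(0)|\ge\delta^C$.

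Thus $\xi=\Xi+O(\delta^{-C})$ on $Y$, for a polynomial $\Xi$ of bounded degree. Restrict $E'$ to $y\in Y$ and repeat the argument with $y$ and $z$ exchanged. We obtain (6.1), on a set of measure at least $\delta^C$, with polynomials $\Xi,\Upsilon$ in place of $\xi,\eta$.

*Step 3: conclusion.* By (F3), for $x$ in a set $X\subset\operatorname{supp}f_0$ of measure at least $\delta^C$, the polynomials $S$ and $\Xi(x+\alpha t)+\Upsilon(x+\beta t)$ in $t$ have the same coefficients up to $O(\delta^{-C})$.

The coefficients of $1$ and $t$ in $S$ vanish. So $\Xi+\Upsilon$ and $\alpha\Xi'+\beta\Upsilon'$ are $O(\delta^{-C})$ on $X$. By (F3), so are their coefficients. Since $\alpha\ne\beta$, the same holds for $\Xi'$ and $\Upsilon'$. Hence $\theta_b(x)=O(\delta^{-C})$ on $X$, and $K\le\delta^{-C}$.

### 6.2. Control by box norms

Now let $d\ge1$, and rescale so that $L_d=1$. Write $\Sigma w$ for the sum of the coordinates of $w$, and set
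$$\|v\|_{s,\tau}^{2^s}=\mathbb E_z\,\mathbb E_{w^0,w^1\in[0,\tau]^s}\prod_\omega\mathcal C^{|\omega|}v(z+\Sigma w^\omega).$$

For bounded $X$, the mean square of its averages over intervals of length $\tau$ is at most
$$\mathbb E_z\big|\mathbb E_{u\in[0,\tau']}X(z+u)\big|^2+O(\tau'/\tau).\tag{6.2}$$
This holds whether the intervals run over all translates or over a partition. So the sides of a box may be shortened, one at a time, at a small cost.

**Lemma 6.2.** *If $|\Lambda|\ge\delta$, then $\|h_d\|_{s,\tau}\ge\delta^C$ for some $s=O(1)$ and $\tau\ge\delta^C$.*

*Proof.* Consider forms $\mathbb E_x\int_J\prod_iv_i(x+R_i(t))\,dt$, possibly with a polynomial phase depending on $x$. We maintain the following properties.

- One of the polynomials is $R_0=0$.
- A distinguished polynomial $R_*$ has maximal degree and carries $h_d$ or $\overline{h_d}$.
- For $i\ne*$, the difference $R_*-R_i$ is nonconstant, with leading coefficient at least $\delta^C$ in modulus.

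Initially $R_*=t^{a_d}$. Cauchy–Schwarz in $x$ removes $v_0$. It gives a form of size at least $\delta^C$ with the polynomials $R_i(t)$ and $R_i(t+u)$, $i\ne0$, for a set of $u$ of measure at least $\delta^C$.

Keep $R_*(t)$ distinguished. Let $D_*\ge2$ be its degree and $c_*$ its leading coefficient. Write
$$R_*(t)-R_i(t+u)=[R_*(t)-R_*(t+u)]+(R_*-R_i)(t+u).$$
Its leading coefficient is $c_i$, $c_i-D_*c_*u$ or $-D_*c_*u$, where $c_i$ is the leading coefficient of $R_*-R_i$. So we can choose $u$ to preserve the third property.

Each step lowers the degree of the phase. We first perform $D$ steps, taking $v_0=1$ each time, and so remove the phase.

After each later step, shift $x$ so as to subtract one polynomial from all the others. Choose an old nonconstant polynomial of least degree, with a leading term different from that of $R_*$. If there is none, subtract $R_*(t+u)$. Merge the factors with constant polynomials into $v_0$.

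The polynomial $R_*$ still has maximal degree. The list of the numbers of distinct leading terms in each degree decreases lexicographically, starting from the top degree, while the family at most doubles. This is the usual PET induction [Be]. After $O(1)$ steps all polynomials are linear.

Let their slopes be $c_*$ and $c_1,\dots,c_s$, so that $|c_*-c_i|\ge\delta^C$. For $w\in[0,\tau]^s$, with $\tau$ a large power of $\delta$, substitute
$$t\mapsto t+\sum_i\frac{w_i}{c_*-c_i},\qquad x\mapsto x-\sum_i\frac{c_iw_i}{c_*-c_i}.$$
The change in the interval $J$ is negligible. The argument of $v_*$ moves by $\Sigma w$, and that of $v_i$ does not depend on $w_i$. Apply (F4). ∎

### 6.3. Degree lowering

Assume Theorem 6.1 for $d-1$ and all permitted sets $\mathcal B$. Write $\Lambda=\mathbb E_z\,h_d(z)\mathcal F(z)$, where
$$\mathcal F(z)=\int_JG_t(z-t^{a_d})\,dt$$
and $G_t(x)$ is the product of all the other factors.

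**Lemma 6.3.** *Let $F=\mu*\mathcal F$, where $\mu$ is a measure of total variation $O(1)$. Suppose $s\ge2$, $\tau\ge\delta$ and $\|F\|_{s,\tau}\ge\delta$. Then $\|F\|_{s-1,\tau'}\ge\delta^C$ for some $\tau'\ge\delta^C$.*

*Proof.* By (6.2) we may take $\tau$ to be a large power of $\delta$. Partition the circle into intervals $I$ of length between $1$ and $2$. Fourier inversion gives, for bounded $X$,
$$\|X\|_{2,\tau}^4\lesssim\tau+\tau^{-1}\,\mathbb E_I\sup_\phi\Big|\int_IX(z)e^{i\phi z}dz\Big|.$$
Apply this to $\Delta_wF(z)=\prod_\omega\mathcal C^{|\omega|}F(z+\omega\cdot w)$, for $w\in[-\tau,\tau]^{s-2}$. We obtain a set $\mathcal W$ of pairs $(I,w)$, of density at least $\delta^C$, and frequencies $\phi_I(w)$ such that
$$\Big|\int_I\Delta_wF(z)\,e^{i\phi_I(w)z}dz\Big|\ge\delta^C\qquad\text{on }\mathcal W.\tag{6.3}$$

Remove the absolute value with a factor $b_I(w)$ that is unimodular on $\mathcal W$ and zero elsewhere. Expand only $F(z+\Sigma w)$ as an integral over $t$ and $d\mu(u)$. Every other factor of $\Delta_wF$ is independent of some $w_i$. So (F4) gives, for some $u$,
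$$\mathbb E_{w^0,w^1}\Big|\mathbb E_z\,\tilde b_I\,e^{i\Phi_Iz}\int_J\prod_\omega\mathcal C^{|\omega|}G_t(z-u+\Sigma w^\omega-t^{a_d})\,dt\Big|\ge\delta^C .$$
Here $I$ is the interval containing $z$, and
$$\Phi_I=\sum_\omega(-1)^{|\omega|}\phi_I(w^\omega).$$
The factor $\tilde b_I$ is bounded, and vanishes unless all $(I,w^\omega)\in\mathcal W$.

Put $x=z-t^{a_d}$. For each $x$, the interval $J$ splits into $O(1)$ subintervals on which $I$ is fixed. Each piece is a form with $d-1$ curved factors, whose phase has the additional term $\Phi_It^{a_d}$.

By part (a) for $d-1$, the terms with $|\Phi_I|\ge K'$ contribute $O(K'^{-c})$. Take $K'=\delta^{-C}$ and fix $w^1$. On a subset of $\mathcal W$ of density at least $\delta^C$ we then have
$$\phi_I(w)=\sum_i\phi_{I,i}(w)+O(K'),$$
where $\phi_{I,i}$ does not depend on $w_i$.

Split $I$ into intervals $I'$ of length $\delta^C/K'$. On each, the error term changes the phase in (6.3) by a negligible amount, up to a constant. Hence
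$$\mathbb E_{I'}\mathbb E_w\Big|\mathbb E_{z\in I'}\Delta_wF(z)\,e^{iz\sum_i\phi_{I,i}(w)}\Big|^2\ge\delta^C .$$
Expand the square and apply (F4) in $w$, which removes the phases:
$$\mathbb E_{w^0,w^1}\mathbb E_{I'}\Big|\mathbb E_{z\in I'}\prod_\omega\mathcal C^{|\omega|}F(z+\Sigma w^\omega)\Big|^2\ge\delta^C .$$
Now (6.2) gives the conclusion. ∎

*Proof of Theorem 6.1.* We first prove (b) for $j=d$. Suppose the change in $\Lambda$ is at least $\delta$.

By Cauchy–Schwarz, $|\Lambda|\gtrsim\delta^2$ when $h_d$ is replaced by $\bar F$, where $F=\mu*\mathcal F$ and $\mu$ is a measure of mass zero and total variation at most $4$, supported in $[-1/K,1/K]$. Lemmas 6.2 and 6.3 give $\|F\|_{1,\tau}\ge\delta^C$ for some $\tau\ge\delta^C$. But $\|F\|_{1,\tau}\lesssim(K\tau)^{-1}$. Thus $K\le\delta^{-C}$.

For (a), and for (b) with $j<d$, replace $h_d$ by $h_d^{K'}$, at a cost $O(K'^{-c})$. The new factor has variation $O(K')$ in $t$, so it can be absorbed into the amplitude. The case $d-1$ then gives $O(K'K^{-c})$. Take $K'$ to be a small power of $K$. ∎

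### 6.4. An $L^2$ version

Return to $\mathbb R$, with $|k|>C_0$. For a nonempty set $\mathcal H$ of levels and an amplitude $\varrho$, let
$$T(x)=\int\prod_{i\in\mathcal H}A_{i,k}(x,t^{a_i})\,e^{i\sum_b\theta_b(x)t^b}\varrho(x,t)\,dt .$$

**Corollary 6.4.** *Suppose that $\max_b|\theta_b|\ge K^2$ on $\operatorname{supp}f_0$, or that some $h_j$ with $j\in\mathcal H$ has spectrum in $|\eta|\ge K^2/\ell_{j,k}$. Let $u$ be an input at the coarsest level of $\mathcal H$. Let $v$ be $f_0$, or an input at another level of $\mathcal H$. If the remaining functions are bounded by $1$, then*
$$\int|f_0T|\lesssim K^{-c}\|u\|_2\|v\|_2 .$$

*Proof.* In the second case, $\|h_j^K\|_q\lesssim K^{-1}\|h_j\|_q$ for all $q$, and Cauchy–Schwarz handles that part. So we may use $h_j-h_j^K$ in place of $h_j$.

Restrict $x$ to an interval $I$ whose length is the coarsest scale. Only values on $CI$ matter, and we normalize the measure there. After periodization, Theorem 6.1 gives the bound $K^{-c}\|u\|_\infty\|v\|_\infty$.

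The map sending $(x,t)$ to the arguments of $u$ and $v$ is injective for each sign of $t$, with Jacobian $\approx|I|$. This gives the bound $\|u\|_1\|v\|_1$. Interpolate, and sum over $I$ by Cauchy–Schwarz. ∎

## 7. The multi-scale analysis: proof of Theorem 2.2

Write $\mathcal X=\sum_k\int_{E_0}|T_{k,\mathbf m}|$, and let $\mathsf E$ be the largest measure among $E_0,E_1,E_2,E'_1,\dots,E'_d$. We prove
$$\mathcal X\lesssim(1+m)^C\,\Pi\quad\text{for all admissible exponents},\tag{7.1}$$
$$\mathcal X\lesssim2^{-\delta m}\,\mathsf E .\tag{7.2}$$

These imply Theorem 2.2. Indeed, the admissible range is open. So the desired tuple of reciprocal exponents is a convex combination of an admissible tuple and the vertex belonging to the largest set, with a fixed small weight on that vertex. Take the corresponding geometric mean of (7.1) and (7.2).

### 7.1. Polynomial growth

If $m_\theta\ge1$, at most one $k$ contributes at each $x$. Then (7.1) follows as in (2.1).

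Otherwise at least two levels have $m_i\ge0$. Fix $t$. Bound each such level by its $\ell^2$ norm in $k$, and bound the other levels by $Mh_j$ or $M_2f\,M_2g$. Apply Hölder's inequality in $x$, and integrate in $t$.

For the curved factors, (F1) and (2.2) give a loss $O(1+m)$. For the pair, Minkowski's inequality bounds the $L^2_tL^r_x\ell^2_k$ norm by the $L^r_xL^2_t\ell^2_k$ norm, since $r\le2$. The latter is controlled by Proposition 5.1(i) and (2.2). This proves (7.1).

### 7.2. Decay when one entry dominates

We may assume $m\ge1$, since (7.1) implies (7.2) for $m=0$. Suppose that only one entry of $\mathbf m$ exceeds $m/(2D)$.

If it is $m_\theta$, then (F2) gives $|T_{k,\mathbf m}|\lesssim2^{-m/(2D)}$. One scale contributes at each point, so (7.2) follows.

If it is $m_i$, write $A_{i,k}^{(m)}=2^{-m}\partial_yA_{i,k}^{\Psi,m}$. The primitive $\Psi$ of $\psi_i$ has mean zero, because $\psi_i$ is even. Integration by parts in $t$ gains $2^{-m/2}$. When $m_\theta\ge1$, this is again enough.

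When $m_\theta=-1$, each resulting term still has two factors built from mean zero kernels. Their squared $L^2(dx\,dt)$ norms sum over $k$ to $O(\mathsf E)$. This follows from Plancherel's theorem and from Proposition 5.1(i) with $p_1=p_2=4$. Cauchy–Schwarz gives (7.2).

### 7.3. Decay in the remaining case

Now two entries exceed $m/(2D)$. So either the phase or some curved factor oscillates as required in Corollary 6.4, with $K\approx2^{m/(4D)}$.

Let $\mathcal H=\{i:m_i\ge1\}$. The other levels are bounded and Lipschitz in $t$, and we absorb them into the amplitude. We distinguish two factors.

- The first is the coarsest level of $\mathcal H$.
- If $m_\theta=-1$, the second is another level of $\mathcal H$. If $m_\theta\ge1$, it is $f_0=\mathbf 1_{E_0}$, restricted to the set where $\Theta_k\approx2^{m_\theta}$.

A distinguished factor other than the pair is a single function $v_k$, and $\sum_k\|v_k\|_2^2\lesssim\mathsf E$.

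Suppose first that the pair is not distinguished. If it belongs to $\mathcal H$, it is an average of translated bounded pairs. Corollary 6.4 and Cauchy–Schwarz in $k$ then give (7.2).

Suppose finally that the pair is distinguished, and let $v_k$ be the other distinguished factor. Apply (5.1) to $\psi_0$ and fix $l$. Put
$$\sigma=c2^{k+m_0+l},\qquad L=\max(2^{-k},2^{-k-m_0-l}),\qquad\mathcal D_k=\mathcal D_{\sigma,L}(f,g,0).$$
By (3.6) and (3.4), $\sum_k\mathcal D_k\lesssim\mathsf E$.

The pair is now a sum, over $3\le|\nu-\nu'|\le R$, of the terms
$$\int f_\nu\big(x+\alpha(2^{-k}t-w)\big)\,g_{\nu'}\big(x+\beta(2^{-k}t-w)\big)\,\Psi(w)\,dw,$$
where $\Psi$ is a normalized Schwartz kernel at a scale at most $L$.

Partition $\mathbb R$ into intervals $J$ of length $L$, and let $0<\epsilon<1$. Call $(\nu,\nu')$ *large for $J$* if $\max([f]_\nu,[g]_{\nu'})\ge\epsilon$ at the centre of $J$. Otherwise call it *small*.

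*Small terms.* Their spectra in $x$ have bounded overlap. This persists after multiplication by a Schwartz majorant of $\mathbf 1_J$ with spectrum $O(1/L)$. So the squared $L^2(dx\,dt)$ norm of the small part is
$$\lesssim\sum_J|J|\sum_{\text{small}}[f]_\nu^2[g]_{\nu'}^2\lesssim\epsilon\,\mathcal D_k .$$
By Cauchy–Schwarz, it contributes $O(\epsilon^{1/2}\mathcal D_k^{1/2}\|v_k\|_2)$.

*Large terms.* Each $J$ has $O(\epsilon^{-2})$ of them. Divide them into $O(\epsilon^{-2})$ classes with the following properties:

- each $J$ occurs at most once in a class;
- the intervals $CJ$ occurring in a class are disjoint;
- the smaller bracket belongs to the same function throughout the class, say to $g$.

For a given class and a given $w$, put
$$\tilde f=\sum_J\mathbf 1_{CJ}\,f_{\nu(J)}(\cdot-\alpha w),\qquad\tilde g=\sum_J\mathbf 1_{CJ}\,g_{\nu'(J)}(\cdot-\beta w).$$
Then $\|\tilde f\|_\infty\lesssim1$, and
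$$\|\tilde g\|_2^2\lesssim(1+|w|/L)^2\sum_J|J|\,[g]_{\nu'(J)}^2\lesssim(1+|w|/L)^2\,\epsilon^{-1}\mathcal D_k .$$
Apply Corollary 6.4 with $\tilde g$ and $v_k$ as the two $L^2$ inputs, and integrate in $w$. The large terms contribute $O(\epsilon^{-5/2}K^{-c}\mathcal D_k^{1/2}\|v_k\|_2)$.

Choose $\epsilon=K^{-c/3}$, apply Cauchy–Schwarz in $k$, and sum in $l$. This proves (7.2), and with it Theorems 2.2 and 1.1. ∎
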